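\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\oJ}{\overline J}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\real}{real}

\theoremstyle{plain}
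\newtheorem{thm}{Theorem}[section]
\newtheorem{thmI}{Theorem}
\renewcommand{\thethmI}{\Alph{thmI}}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exe}[thm]{Example}
\newtheorem{rmq}[thm]{Remark}

\title[Macdonald formula over the integers]{Macdonald formula and support theorem for planar curves over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rational cohomology of Hilbert schemes of points on an integral curve with planar singularities is determined by the perverse filtration on the cohomology of its compactified Jacobian. We prove this Macdonald formula with integer coefficients. For families with a section and with smooth relative compactified Jacobian, we lift it to integral relative Chow motives, and show that the summands realize to intersection complexes in every characteristic. In particular, the support theorem for Hilbert schemes and compactified Jacobians holds with modular coefficients.
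\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $C$ be an integral projective curve of arithmetic genus $g$ with planar singularities. Denote by $C^{[n]}$ its Hilbert scheme of $n$ points, and by $\oJ_C$ its compactified Jacobian. When $C$ is smooth, Macdonald \cite{Mac} showed that
\[
H^i(C^{[n]},\ZZ)\simeq\bigoplus_{\substack{k+j\leq n\\ k+2j=i}}H^k(\oJ_C,\ZZ).
\]
Maulik--Yun \cite{MY} and Migliorini--Shende \cite{MS} extended this formula to singular $C$, with rational coefficients. The group $H^k(\oJ_C)$ is then replaced by the $k$-th graded piece of a perverse filtration. Both papers deduce the formula from a support theorem for relative Hilbert schemes, which is parallel to Ng\^o's support theorem \cite{Ngo} for relative compactified Jacobians.

These results have been developed in several directions. Rennemo \cite{Ren} obtained the formula from an action of a Weyl algebra. Migliorini, Shende and Viviani \cite{MSV} treated reducible curves. Maulik, Shen and Yin \cite{MSY} lifted the decomposition of the relative compactified Jacobian to rational Chow motives, as predicted by the motivic decomposition conjecture of Corti and Hanamura \cite{CH}.

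Each of these arguments needs characteristic zero coefficients. They rely on the decomposition theorem \cite{BBD}, on the representation theory of the Weyl algebra, or on the Chern character of the Poincar\'e sheaf. The decomposition theorem is false in general with coefficients in $\FF_p$, see \cite{JMW}, and it already fails for elliptic surfaces (Example~\ref{ex:reducible}). As far as we know, it has remained open whether the Macdonald formula for singular curves and the support theorem hold over $\ZZ$ or over $\FF_p$. We show that they do.

Let $\kk$ be $\ZZ$ or any field. Choose two distinct smooth points $\sigma,\sigma'\in C$, and put $U=C\setminus\{\sigma\}$. Adding $\sigma'$ embeds $U^{[k-1]}$ into $U^{[k]}$, and we set
\[
W^i_k(C)=H^i(U^{[k]},U^{[k-1]};\kk).
\]

\begin{thmI}[Theorem~\ref{thm:curve}]\label{thm:A}
We have $W^*_k(C)=0$ for $k>2g$, and $W^i_{2g-k}(C)\simeq W_k^{i-2(g-k)}(C)$ for $0\leq k\leq 2g$. For all $n$ and $i$,
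\[
H^i(C^{[n]},\kk)\simeq\bigoplus_{k+j\leq n}W_k^{i-2j}(C),\qquad
H^i(\oJ_C,\kk)\simeq\bigoplus_{k=0}^{2g}W^i_k(C).
\]
\end{thmI}

The groups $W^*_k(C)$ are the graded pieces of the perverse filtration with coefficients in $\kk$. The theorem accounts for torsion as well. For instance, all the Hilbert schemes of $C$ have torsion-free cohomology if and only if $\oJ_C$ does.

\subsection{Families of curves}
Let $\pi:\cC\to B$ be a flat projective family of integral locally planar curves over a smooth base of dimension $b$. Write $\pi_n:\cC^{[n]}\to B$ for the relative Hilbert scheme, and $\pi_J:\oJ\to B$ for the relative compactified Jacobian. We call the family \emph{regular} if the total space $\oJ$ is smooth, and \emph{pointed} if it is equipped with a section passing through smooth points of the fibers. Let $\cL$ be the local system $R^1\pi_*\kk$ on the locus of smooth curves.

\begin{thmI}[Theorem~\ref{thm:support}, Corollary~\ref{cor:support}]\label{thm:B}
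For a pointed regular family, we have
\begin{align*}
R\pi_{n*}\kk[b]&\simeq\bigoplus_{k+j\leq n}\IC(\Lambda^k\cL)[-k-2j],\\
R\pi_{J*}\kk[b]&\simeq\bigoplus_{k=0}^{2g}\IC(\Lambda^k\cL)[-k].
\end{align*}
For any regular family, the perverse cohomology sheaves of $R\pi_{n*}\kk$ and $R\pi_{J*}\kk$ are intermediate extensions from the locus of smooth curves.
\end{thmI}

The last assertion applies to the $GL_m$ Hitchin fibration over the locus of integral spectral curves, whenever its total space is smooth. It thus gives Ng\^o's support theorem in this case with arbitrary coefficients. Note that the local systems $\Lambda^k\cL$ need not be semisimple in positive characteristic, and we make no claim of semisimplicity.

The decompositions above are cut out by algebraic cycles with integer coefficients.

\begin{thmI}[Theorems~\ref{thm:motive} and~\ref{thm:support}]\label{thm:C}
For a pointed regular family, there exist integral Chow motives $W_0,\ldots,W_{2g}$ over $B$ with $W_k^\vee\simeq W_k(k)$, such that
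\[
h(\cC^{[n]})\simeq\bigoplus_{k+j\leq n}W_k(-j),\qquad h(\oJ)\simeq\bigoplus_{k=0}^{2g}W_k.
\]
For every $\kk$, the realization of $W_k$ is $\IC(\Lambda^k\cL)[-k-b]$.
\end{thmI}

Thus the motivic decomposition conjecture holds for the maps $\pi_n$ and $\pi_J$ of a pointed regular family, and no denominators are needed.

The proof has two steps. First, we split the operation of adding the marked point by means of transfers. For symmetric products this device goes back to Steenrod and Dold \cite{Ste,Dol}, and for families of smooth curves an integral decomposition of Chow groups was obtained by Moonen and Polishchuk \cite{MP}. Our transfers play the role of divided powers of one of Rennemo's operators. We never have to compute the composition of two of them, which lets us avoid the singularities of nested Hilbert schemes.

Second, we observe that the stalks of $W_k$ are summands of the cohomology of Hilbert schemes of \emph{affine} curves. Artin vanishing bounds them from above, and self-duality does the rest. This combination is familiar from Beilinson's basic lemma \cite{Bei}. We use neither the decomposition theorem nor the rational form of the results.

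\subsection{Further questions}
We only treat integral curves. For reducible fibers the direct image need not be a sum of shifted intersection complexes modulo $p$, and we do not determine the primes for which the results of \cite{MSV} survive. We also do not decide whether $H^*(\oJ_C,\ZZ)$ can have torsion for an integral locally planar curve $C$.

\subsection{Organization of the paper}
Section~\ref{sec:motives} fixes our conventions on relative motives. In Section~\ref{sec:hilb} we construct the transfers and prove two commutation relations. The motives $W_k$ are defined in Section~\ref{sec:mac}, and their realizations are computed in Section~\ref{sec:support}. Section~\ref{sec:curve} contains the applications to a single curve and to punctual Hilbert schemes.

\subsubsection*{Notations}
We work over $\CC$, and sheaves are taken in the analytic topology. The ring $\kk$ is either $\ZZ$ or a field. Chow groups always have integer coefficients. The summation indices $j,k$ are non-negative, and Hilbert schemes of a negative number of points are empty. We write $\delta(C)$ for the difference between the arithmetic and the geometric genus of $C$.

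\section{Relative Chow motives}\label{sec:motives}

\subsection{Correspondences}
Let $B$ be a smooth connected quasi-projective variety of dimension $b$. We denote by $\cM$ the category of relative Chow motives of \cite{CH}, taken with integer coefficients. It is the idempotent completion of the additive category generated by objects $h(X)(s)$, where $s\in\ZZ$, and $X$ is a smooth connected variety with a projective morphism to $B$. Morphisms are given by
\[
\Hom\big(h(X)(s),h(Y)(t)\big)=\CH_{\dim Y+s-t}(Y\times_BX),
\]
and they are composed by the refined intersection product \cite[Chapter 6]{Ful}. Transposition of cycles defines a duality on $\cM$, with $h(X)^\vee=h(X)(\dim X-b)$.

The graph of a $B$-morphism $f:Y\to X$ defines morphisms
\[
f^*:h(X)\to h(Y),\qquad f_*:h(Y)\to h(X)(\dim X-\dim Y),
\]
which are dual to each other up to a twist. We will use the following standard rules.
\begin{enumerate}[(M1)]
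\item For a correspondence $\Gamma$, the composition $f^*\circ\Gamma$ is the refined pullback of $\Gamma$ along $f$, and $\Gamma\circ f^*=(\id\times f)_*\Gamma$.
\item If $i:D\to X$ is the inclusion of a smooth divisor, then $i_*i^*$ and $i^*i_*$ are the multiplications by $c_1(\cO(D))$ and $c_1(i^*\cO(D))$.
\item If $f:Y\to X$ is the projectivization of a vector bundle of rank $m+1$, and $\xi\in\CH^1(Y)$ restricts to the hyperplane class on the fibers, then the maps $\xi^jf^*$ give an isomorphism $\bigoplus_{j=0}^mh(X)(-j)\simeq h(Y)$.
\end{enumerate}

\subsection{Realization}
Let $p_X:X\to B$ denote the structure map. Verdier duality identifies the Borel--Moore homology of $Y\times_BX$ with $\Hom^*(Rp_{X*}\kk,Rp_{Y*}\kk)$, and convolution with composition. See \cite[\S 8.6]{CG} and \cite[\S 2]{CH}; the argument only uses the six operations, and applies to any $\kk$. Since $D^b_c(B,\kk)$ is idempotent complete, taking cycle classes gives an additive functor
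\[
\real:\cM\to D^b_c(B,\kk),\qquad h(X)(s)\mapsto Rp_{X*}\kk[2s].
\]
It sends $f^*$ and $f_*$ to the usual pullback and Gysin maps. If $\mathbb D$ denotes Verdier duality, then
\begin{equation}\label{eq:dual}
\real(M^\vee)\simeq\mathbb D(\real M)[-2b].
\end{equation}

Let $\mathcal E$ be a local system on a dense Zariski open subset $B^\circ\subset B$. Its intermediate extension $\IC(\mathcal E)$ is characterized as follows \cite[2.1.9, \S 3.3]{BBD}. It is the unique constructible complex $P$ extending $\mathcal E[b]$ such that, for each stratum $i_S:S\to B\setminus B^\circ$ of an adapted stratification,
\begin{equation}\label{eq:IC}
\cH^m(i_S^*P)=0\ \text{ for } m\geq-\dim S,\qquad \cH^m(i_S^!P)=0\ \text{ for } m\leq-\dim S.
\end{equation}

\subsection{Reduction modulo a divisor class}
Let $\psi\in\CH^1(B)$. Multiplication by $\psi$ defines morphisms $M(-1)\to M$, which commute with all relative correspondences. Hence the morphisms of the form $\psi\circ f$ make up a two-sided ideal in $\cM$, stable under twists and duality. Let $\oM$ be the quotient of $\cM$ by this ideal. It has the same objects as $\cM$.

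\begin{lm}\label{lm:quotient}
\leavevmode
\begin{enumerate}[(a)]
\item The category $\oM$ is idempotent complete, and two objects are isomorphic in $\oM$ if and only if they are isomorphic in $\cM$.
\item For any point $x\in B$, the functor $M\mapsto\cH^*(\real M)_x$ factors through $\oM$.
\end{enumerate}
\end{lm}
\begin{proof}
Since $\psi^{b+1}=0$, the ideal is nilpotent. Idempotents lift modulo a nilpotent ideal, and any lift of an isomorphism is an isomorphism. This proves (a). On realizations, $\psi$ acts through its class in $H^2(B,\kk)$. This class vanishes on a small ball around $x$, which proves (b).
\end{proof}

\section{Hilbert schemes of planar curves}\label{sec:hilb}

\subsection{Regular families}
By a \emph{family} we mean a flat projective morphism $\pi:\cC\to B$ whose fibers $C_x$ are integral locally planar curves of arithmetic genus $g$. Its relative compactified Jacobian $\oJ$ parameterizes torsion-free sheaves of rank $1$ and degree $0$ on the fibers, and is projective over $B$ \cite{AK}. Let $\cC^\sm\subset\cC$ be the smooth locus of $\pi$. As in the introduction, a family is regular if $\oJ$ is smooth, and pointed if a section $\sigma:B\to\cC^\sm$ is given.

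Write $X_n=\cC^{[n]}$. For a pointed family we have the Abel--Jacobi maps
\[
A_n:X_n\to\oJ,\qquad Z\mapsto I_Z(n\sigma).
\]
We collect the known results that we need.

\begin{prop}\label{prop:known}
\leavevmode
\begin{enumerate}[(a)]
\item For an integral locally planar curve $C$, the schemes $C^{[n]}$ and $\oJ_C$ are irreducible, of dimensions $n$ and $g$ respectively.
\item For a pointed family and $n\geq 2g-1$, the spaces $\Hom(F,\cO(n\sigma))$, $F\in\oJ$, form a vector bundle $E_n$ of rank $n+1-g$, and $A_n$ is the bundle of lines in $E_n$.
\item In a regular family, the locus $\{x\in B:\delta(C_x)\geq d\}$ has codimension at least $d$, for every $d$.
\item Every integral locally planar projective curve is a fiber of a regular family.
\end{enumerate}
\end{prop}
\begin{proof}
For (a) see \cite{AIK,BGS}, and for (b) see \cite[\S 8]{AK}. Part (c) is the Severi inequality. It follows from the smoothness criterion of \cite{FGS} and the description of equigeneric deformations in \cite{DH}; see \cite[\S 4]{MSY}. For (d), one takes a family which induces a versal deformation of the singularities, see \cite{FGS,MS}.
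\end{proof}

After an \'etale base change, any family acquires a section through a prescribed smooth point of a fiber. Regularity is preserved by such a base change. Unless stated otherwise, $\pi$ will be a pointed regular family.

A point $y\in\cC^\sm$ is a Cartier divisor on its fiber. Multiplying ideals, we obtain a morphism
\[
\alpha:X_n\times_B\cC^\sm\to X_{n+1},\qquad (Z,y)\mapsto Z+y.
\]

\begin{lm}
The variety $X_n$ is smooth and irreducible, of dimension $b+n$.
\end{lm}
\begin{proof}
It is proper over $B$ with irreducible fibers of dimension $n$, hence irreducible of dimension $b+n$. For large $n$ it is smooth by Proposition~\ref{prop:known}(b). The map $\alpha$ is a local analytic isomorphism at any point $(Z,y)$ with $y\notin Z$. Therefore smoothness of $X_{n+1}$ implies that of $X_n$.
\end{proof}

\subsection{Adding the marked point}
Consider the closed embedding
\[
i:X_{n-1}\to X_n,\qquad Z\mapsto Z+\sigma.
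\]
Its image is the divisor $D_n$ of subschemes containing $\sigma$, and we have $A_n\circ i=A_{n-1}$.

Let us describe this divisor in local coordinates. Take a subscheme $Z\subset C_x$ of length $n$, which has multiplicity $a$ at $\sigma(x)$. Over a small ball around $x$, identify a neighborhood of the section with the product of this ball and a disc $\Delta\subset\CC$, so that $\sigma$ corresponds to $0\in\Delta$. We take $\Delta$ so small that its closure contains no other point of $Z$. Any subscheme close to $Z$ is the disjoint union of its part in $\Delta$ and of the rest. We thus get a local analytic isomorphism
\begin{equation}\label{eq:chart}
X_n\simeq\Sym^a\Delta\times X_{n-a}\qquad\text{near } Z,
\end{equation}
compatible with the maps to $B$. We regard points of $\Sym^a\Delta$ as monic polynomials $P$ of degree $a$. Then $D_n$ is given by the equation $P(0)=0$.

Put $h_n=h(X_n)$, and define
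\[
r=i^*:h_n\to h_{n-1},\qquad \gamma=i_*:h_{n-1}(-1)\to h_n.
\]
From now on, $\psi\in\CH^1(B)$ is the first Chern class of the normal bundle $N_\sigma$ of the section.

\begin{lm}\label{lm:commute}
We have $r\gamma=\gamma r+\psi$ as morphisms $h_n(-1)\to h_n$.
\end{lm}
\begin{proof}
In the chart \eqref{eq:chart}, adding a point $y\in\Delta$ multiplies $P(0)$ by $-y$. Adding a point away from the section does not change $P$. Therefore
\[
\alpha^*D_{n+1}=(D_n\times_B\cC^\sm)+(X_n\times_B\sigma(B)).
\]
Restricting the associated line bundles to $X_n\times_B\sigma(B)$, we get
\[
i^*\cO(D_{n+1})\simeq\cO(D_n)\otimes\pi_n^*N_\sigma.
\]
The claim now follows from (M2).
\end{proof}

\subsection{Transfers}
Let $X_n^\circ\subset X_n$ be the open set of subschemes contained in $\cC^\sm$. Consider
\[
T^\circ_{n,k}=\{(Z',Z)\in X^\circ_{n+k}\times_BX^\circ_n: Z\subset Z'\}.
\]
Addition of divisors identifies it with $X^\circ_n\times_BX^\circ_k$, so it is smooth of dimension $b+n+k$.

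\begin{defi}
Let $T_{n,k}$ be the closure of $T^\circ_{n,k}$ in $X_{n+k}\times_BX_n$, with its reduced structure. The \emph{transfer} is the morphism $t_k=[T_{n,k}]:h_n\to h_{n+k}$.
\end{defi}

Note that $t_0=\id$. We do not need to know whether $T_{n,k}$ is the whole nested Hilbert scheme.

\begin{prop}\label{prop:transfer}
For $k\geq1$, we have $rt_k=t_kr+t_{k-1}$ as morphisms $h_n\to h_{n+k-1}$.
\end{prop}
\begin{proof}
Identify $X_{n+k-1}$ with $D_{n+k}$. By (M1), it suffices to prove the equality of cycles
\begin{equation}\label{eq:cycles}
D_{n+k}\cdot[T_{n,k}]=(i\times i)_*[T_{n-1,k}]+(i\times\id)_*[T_{n,k-1}].
\end{equation}
The left-hand side makes sense as a cycle, because $T_{n,k}$ does not map into $D_{n+k}$. We can check \eqref{eq:cycles} locally in the analytic topology.

All three cycles are supported on the closed set of pairs $(Z',Z)$ with $Z\subset Z'$. Fix such a pair. Let $a$ and $a+c$ be the multiplicities of $Z$ and $Z'$ at the marked point, so that $0\leq c\leq k$. Using \eqref{eq:chart} for both subschemes, we identify $X_{n+k}\times_BX_n$ near $(Z',Z)$ with
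\[
(\Sym^{a+c}\Delta\times\Sym^a\Delta)\times(X_{n+k-a-c}\times_BX_{n-a}).
\]
Let $G\subset\Sym^{a+c}\Delta\times\Sym^a\Delta$ be the closed submanifold of pairs $(PQ,P)$, where $P\in\Sym^a\Delta$ and $Q\in\Sym^c\Delta$. The coefficients of $P$ and $Q$ are coordinates on $G$.

Inclusion of subschemes is tested separately in $\Delta$ and outside of it, and $\Delta$ lies in the smooth locus. In our chart we therefore have $T^\circ_{n,k}=G\times T^\circ_{n-a,k-c}$. Taking closures, we get
\[
T_{n,k}=G\times T',\qquad T'=T_{n-a,k-c}.
\]
The same argument gives
\begin{align*}
(i\times i)(T_{n-1,k})&=\{P(0)=0\}\times T',\\
(i\times\id)(T_{n,k-1})&=\{Q(0)=0\}\times T'.
\end{align*}
The first set is empty if $a=0$, and the second one if $c=0$. The equation of $D_{n+k}$ restricts to $P(0)Q(0)$ on $G\times T'$. Each of the two factors is either a coordinate on $G$ or the constant $1$, and $T'$ is reduced. This proves \eqref{eq:cycles}.
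\end{proof}

\begin{corr}\label{cor:split}
In $\cM$, the morphism $r:h_n\to h_{n-1}$ is a split epimorphism, and $\gamma:h_{n-1}(-1)\to h_n$ is a split monomorphism.
\end{corr}
\begin{proof}
Define $s:h_{n-1}\to h_n$ by $s=\sum_{k=1}^n(-1)^{k-1}t_kr^{k-1}$. By Proposition~\ref{prop:transfer},
\[
rs=\sum_{k=1}^n(-1)^{k-1}\big(t_kr^k+t_{k-1}r^{k-1}\big)=\id+(-1)^{n-1}t_nr^n=\id,
\]
since $r^n$ vanishes on $h_{n-1}$. The claim about $\gamma$ follows by duality.
\end{proof}

\section{Motivic Macdonald formula}\label{sec:mac}

In this section we work in the category $\oM$ attached to the class $\psi$. There $r$ and $\gamma$ commute, by Lemma~\ref{lm:commute}.

\subsection{Primitive motives}
By Corollary~\ref{cor:split} and Lemma~\ref{lm:quotient}(a), the following objects exist and are direct summands of $h_n$:
\[
V_n=\Coker(\gamma:h_{n-1}(-1)\to h_n),\qquad K_n=\Ker(r:h_n\to h_{n-1}).
\]
We obtain a commutative diagram with split exact rows:
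\begin{equation}\label{eq:diagram}
\begin{tikzcd}
0\ar[r]&h_{n-1}(-1)\ar[r,"\gamma"]\ar[d,"r"]&h_n\ar[r]\ar[d,"r"]&V_n\ar[r]\ar[d,"\bar r"]&0\\
0\ar[r]&h_{n-2}(-1)\ar[r,"\gamma"]&h_{n-1}\ar[r]&V_{n-1}\ar[r]&0.
\end{tikzcd}
\end{equation}
The composition $h_n\to h_{n-1}\to V_{n-1}$ is a split epimorphism, hence so is $\bar r$.

\begin{defi}
The $n$-th \emph{primitive motive} is $W_n=\Ker(\bar r:V_n\to V_{n-1})$.
\end{defi}

By construction, $h_n\simeq V_n\oplus h_{n-1}(-1)$ and $V_n\simeq W_n\oplus V_{n-1}$. Induction on $n$ gives
\begin{equation}\label{eq:decomp}
V_n\simeq\bigoplus_{k\leq n}W_k,\qquad h_n\simeq\bigoplus_{k+j\leq n}W_k(-j).
\end{equation}

\begin{lm}\label{lm:selfdual}
We have $W_n^\vee\simeq W_n(n)$.
\end{lm}
\begin{proof}
Apply $\Hom(M,-)$ to \eqref{eq:diagram}. All vertical maps become surjective. By the snake lemma, the sequence
\[
0\to K_{n-1}(-1)\xrightarrow{\gamma}K_n\to W_n\to0
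\]
becomes exact for every $M$. It is therefore split exact.

On the other hand, we have $h_n^\vee=h_n(n)$, and duality exchanges $r$ with $\gamma$. Hence $V_n^\vee\simeq K_n(n)$, and the dual of $0\to W_n\to V_n\to V_{n-1}\to0$ is the split exact sequence
\[
0\to K_{n-1}(n-1)\xrightarrow{\gamma}K_n(n)\to W_n^\vee\to0.
\]
Comparing the two sequences proves the lemma.
\end{proof}

\subsection{Comparison with the compactified Jacobian}
Let $a_n$ be the composition of $A_n^*:h(\oJ)\to h_n$ with the projection to $V_n$. Since $A_n\circ i=A_{n-1}$, we have $\bar ra_n=a_{n-1}$.

\begin{lm}\label{lm:AJ}
The morphism $a_n$ is an isomorphism for $n\geq2g$, and a split epimorphism for all $n$.
\end{lm}
\begin{proof}
Let $n\geq 2g$. By Proposition~\ref{prop:known}(b), the embedding $i$ is the projectivization of the inclusion of the corank one subbundle $E_{n-1}\subset E_n$. Thus $\xi=[D_n]$ and $i^*\xi$ are relative hyperplane classes on $X_n$ and $X_{n-1}$. By the projection formula,
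\[
\gamma\circ(i^*\xi)^jA_{n-1}^*=\xi^{j+1}A_n^*.
\]
In the decomposition $h_n\simeq\bigoplus_{j=0}^{n-g}h(\oJ)(-j)$ of (M3), the morphism $\gamma$ is therefore the inclusion of the summands with $j\geq1$. So $a_n$ is an isomorphism. For $n<2g$, we have $a_n=\bar r^{\,2g-n}a_{2g}$.
\end{proof}

\begin{thm}\label{thm:motive}
We have $W_k=0$ for $k>2g$. In $\cM$, there are isomorphisms
\[
h(\cC^{[n]})\simeq\bigoplus_{k+j\leq n}W_k(-j),\qquad h(\oJ)\simeq\bigoplus_{k=0}^{2g}W_k,\qquad W_k^\vee\simeq W_k(k).
\]
\end{thm}
\begin{proof}
By Lemma~\ref{lm:AJ}, the map $\bar r:V_k\to V_{k-1}$ is invertible for $k>2g$, and $h(\oJ)\simeq V_{2g}$. Together with \eqref{eq:decomp} and Lemma~\ref{lm:selfdual}, this proves all the claims in $\oM$. They hold in $\cM$ by Lemma~\ref{lm:quotient}(a).
\end{proof}

\section{Support theorem}\label{sec:support}

\subsection{Hilbert schemes of affine curves}
Let $C$ be an integral locally planar projective curve, and write $\delta=\delta(C)$. Let $Y_m\subset C^{[m]}$ be the closed set of subschemes supported on the singular locus. The following estimates are classical.

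\begin{lm}\label{lm:dim}
For $m\geq1$, we have $\dim Y_m\leq m-1$ and $\dim Y_m\leq\delta$.
\end{lm}
\begin{proof}
The first inequality holds because $Y_m$ is a proper closed subset of the irreducible scheme $C^{[m]}$.

Let $\nu:\widetilde C\to C$ be the normalization. The ideal $I_Z\cO_{\widetilde C}\simeq\nu^*I_Z/\text{torsion}$ takes finitely many values for $Z\in Y_m$. Let $Y\subset Y_m$ be a locally closed subvariety on which it is constant. Fix a smooth point $\sigma$, and consider the map
\[
Y\times\Pic^0(C)\to\oJ_C,\qquad(Z,L)\mapsto I_Z\otimes L(m\sigma).
\]
Suppose that $(Z,L)$ and $(Z',L')$ have the same image. Pulling back to $\widetilde C$ modulo torsion, we get $\nu^*L\simeq\nu^*L'$. If moreover $L=L'$, then $I_{Z'}=fI_Z$ for a rational function $f$. This function has neither zeros nor poles on $\widetilde C$, so $Z=Z'$.

Each fiber of our map thus injects into a coset of $\Ker\nu^*$, which has dimension $\delta$. Hence $\dim Y+g\leq\dim\oJ_C+\delta=g+\delta$.
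\end{proof}

\begin{prop}\label{prop:vanish}
Let $U$ be the complement of a smooth point in $C$. Then
\[
H^i(U^{[n]},\kk)=0\qquad\text{for } i>n+\max(\delta-1,0).
\]
\end{prop}
\begin{proof}
The Hilbert--Chow map $\rho:U^{[n]}\to\Sym^nU$ is proper, and its target is affine. Let $S_m\subset\Sym^nU$ be the locus of cycles whose part on the singular points has degree $m$. It has dimension $n-m$ when it is not empty. Every fiber of $\rho$ over $S_m$ is homeomorphic to a closed subset of $Y_m$. By proper base change, $R^q\rho_*\kk$ vanishes on $S_m$ unless $q\leq2\dim Y_m$.

Artin's vanishing theorem says that a constructible sheaf on an affine variety has no cohomology above the dimension of its support, see \cite[\S 4.1]{Dim}. So if $H^p(\Sym^nU,R^q\rho_*\kk)\neq0$, there is an $m$ with $S_m\neq\emptyset$ such that
\[
p\leq n-m,\qquad q\leq2\dim Y_m.
\]
For $m=0$ this gives $p+q\leq n$. For $m\geq1$, Lemma~\ref{lm:dim} gives $q\leq(m-1)+\delta$, so that $p+q\leq n+\delta-1$. The Leray spectral sequence completes the proof.
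\end{proof}

\subsection{Stalks of primitive motives}
We return to a pointed regular family, and write $\cV_n=\real V_n$, $\cW_n=\real W_n$. Fix $x\in B$, and put $C=C_x$, $U=C\setminus\{\sigma(x)\}$. Let $i':U^{[n-1]}\to U^{[n]}$ be the addition of a smooth point $\sigma'\in U$.

\begin{lm}\label{lm:stalk}
Restriction from $C^{[n]}$ to $U^{[n]}$ induces an isomorphism
\[
\cH^*(\cV_n)_x\simeq H^*(U^{[n]},\kk),
\]
under which $\bar r$ becomes $(i')^*$. In particular, $\cH^*(\cW_n)_x\simeq H^*(U^{[n]},U^{[n-1]};\kk)$, and this is a direct summand of $H^*(U^{[n]},\kk)$.
\end{lm}
\begin{proof}
By Lemma~\ref{lm:quotient}(b), we may take stalks in the diagram \eqref{eq:diagram}. The realization of $\gamma$ is the direct image of the morphism $i_*\kk[-2]\to\kk$ given by the Thom class of $D_n$. By \eqref{eq:chart}, the pair $(X_n,D_n)$ is locally isomorphic over $B$ to the product of $D_n$ with a pointed disc. Hence this class restricts to a Thom class for $C^{[n-1]}\subset C^{[n]}$. The stalk of $\gamma$ therefore fits into the Gysin sequence
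\[
\cdots\to H^{*-2}(C^{[n-1]},\kk)\xrightarrow{\gamma}H^*(C^{[n]},\kk)\to H^*(U^{[n]},\kk)\to\cdots.
\]
Since $\gamma$ is injective in all degrees, its cokernel is $H^*(U^{[n]},\kk)$.

The smooth locus of $C$ is connected. Thus the two maps $C^{[n-1]}\to C^{[n]}$ adding $\sigma(x)$ and $\sigma'$ are homotopic. The second one restricts to $i'$, so $\bar r=(i')^*$. The last assertion follows, because $\bar r$ is split surjective.
\end{proof}

\subsection{Intersection complexes}
Let $B^\circ\subset B$ be the locus of smooth curves. It is dense by Proposition~\ref{prop:known}(c). Recall that $\cL=R^1\pi_*\kk|_{B^\circ}$.

\begin{thm}\label{thm:support}
We have $\cW_k\simeq\IC(\Lambda^k\cL)[-k-b]$.
\end{thm}
\begin{proof}
Put $P=\cW_k[k+b]$. By Theorem~\ref{thm:motive} and \eqref{eq:dual}, we have $\mathbb DP\simeq P$. By Lemma~\ref{lm:stalk} and Proposition~\ref{prop:vanish},
\begin{equation}\label{eq:bound}
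\cH^m(P)_x=0\qquad\text{for } m>-b+\max(\delta(C_x)-1,0).
\end{equation}
We will use the following observation, which is valid for $\kk=\ZZ$ as well. If a complex on a smooth variety of dimension $d$ has locally constant cohomology sheaves, placed in degrees at most $e$, then its Verdier dual lies in degrees at least $-e-2d$.

Over $B^\circ$, the complex $\cW_k$ is a summand of $R\pi_{J*}\kk$, so its cohomology sheaves are locally constant. By \eqref{eq:bound} and self-duality, $P|_{B^\circ}$ is concentrated in degree $-b$. Thus $\cW_k|_{B^\circ}$ is concentrated in degree $k$, for every $k$. The isomorphism $R\pi_{J*}\kk\simeq\bigoplus_k\cW_k$ now gives
\[
\cH^k(\cW_k)|_{B^\circ}\simeq R^k\pi_{J*}\kk|_{B^\circ}\simeq\Lambda^k\cL.
\]

Choose a stratification adapted to $P$, such that $\delta$ is constant on strata. Let $S\subset B\setminus B^\circ$ be a stratum. By Proposition~\ref{prop:known}(c), we have $1\leq\delta\leq b-\dim S$ on $S$. Then \eqref{eq:bound} shows that $i_S^*P$ lies in degrees at most $-\dim S-1$. Consequently, $i_S^!P\simeq\mathbb D(i_S^*P)$ lies in degrees at least $-\dim S+1$. These are the conditions \eqref{eq:IC}.
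\end{proof}

Theorems~\ref{thm:motive} and~\ref{thm:support} prove Theorem~\ref{thm:C}, as well as the two formulas in Theorem~\ref{thm:B}. The remaining assertion does not require a section.

\begin{corr}\label{cor:support}
For any regular family, we have
\[
{}^p\cH^{m+b}(R\pi_{J*}\kk)\simeq\IC(\Lambda^m\cL),\qquad
{}^p\cH^{m+b}(R\pi_{n*}\kk)\simeq\IC(R^m\pi_{n*}\kk|_{B^\circ}).
\]
Moreover, $\IC(\Lambda^m\cL_\ZZ)\otimes^L_\ZZ\kk\simeq\IC(\Lambda^m\cL_\kk)$, where the subscript indicates the coefficient ring.
\end{corr}
\begin{proof}
Over $B^\circ$ the isomorphisms are clear. It remains to check the conditions \eqref{eq:IC} for the left-hand sides. These conditions are local for the \'etale topology, so we may assume that the family is pointed. The claims then follow from Theorems~\ref{thm:motive} and~\ref{thm:support}, since realization commutes with extension of scalars.
\end{proof}

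\subsection{Counterexamples}
The formulas in Theorem~\ref{thm:B} need both the section and the irreducibility of fibers, already for $n=1$.

\begin{exe}
Let $\cC\to B$ be the family of all integral plane cubics, with $B\subset\PP^9$. Then $\cC$ is the complement of a closed subset of codimension $2$ in a $\PP^8$-bundle over $\PP^2$. The family is regular, because $\oJ\simeq\cC$ \'etale locally on $B$. The group $H^2(\cC,\ZZ)$ is generated by the hyperplane classes of $\PP^2$ and $\PP^9$. Its image in the second cohomology of a smooth fiber therefore has index $3$. Hence $\ZZ[-2]$ is not a direct summand of $R\pi_*\ZZ$.
\end{exe}

\begin{exe}\label{ex:reducible}
Let $\pi:\cC\to B$ be a smooth elliptic surface with a section, having a fiber $C_x$ of type $I_2$. Take $\kk=\FF_2$. We have $\dim H^2(C_x,\kk)=2$, while shifted intersection complexes with full support account for only one dimension. If $R\pi_*\kk$ were a sum of shifted intersection complexes, it would thus contain the skyscraper $\kk_x[-2]$. The multiplicity of this summand is the rank of the intersection form on $H_2(C_x,\kk)$, see \cite[\S 3]{JMW}. This form has matrix $\left(\begin{smallmatrix}-2&2\\2&-2\end{smallmatrix}\right)$, which is zero modulo $2$.
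\end{exe}

\section{Cohomology of Hilbert schemes of a single curve}\label{sec:curve}

\subsection{Macdonald formula}
Let $C$ be an integral locally planar projective curve of arithmetic genus $g$, with distinct smooth points $\sigma,\sigma'$. By Proposition~\ref{prop:known}(d), we can write $C=C_x$ for a pointed regular family whose section passes through $\sigma$. Lemma~\ref{lm:stalk} identifies the groups $W^i_k(C)$ of the introduction with $\cH^i(\cW_k)_x$.

\begin{thm}\label{thm:curve}
We have $W^*_k(C)=0$ for $k>2g$, and $W^i_{2g-k}(C)\simeq W_k^{i-2(g-k)}(C)$ for $0\leq k\leq2g$. Moreover,
\[
H^i(C^{[n]},\kk)\simeq\bigoplus_{k+j\leq n}W_k^{i-2j}(C),\qquad
H^i(\oJ_C,\kk)\simeq\bigoplus_{k=0}^{2g}W^i_k(C).
\]
The second isomorphism splits the perverse filtration, whose $k$-th step is the image of the stalk cohomology of ${}^p\tau_{\leq k+b}R\pi_{J*}\kk$ at $x$.
\end{thm}
\begin{proof}
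The vanishing and the two decompositions follow from Theorem~\ref{thm:motive} by proper base change. By Theorem~\ref{thm:support}, the summand $\cW_k$ lies in perverse degree $k+b$, which gives the last assertion. Finally, the intersection form on $\cL$ is unimodular and $\Lambda^{2g}\cL$ is trivial. Hence
\[
\Lambda^{2g-k}\cL\simeq(\Lambda^k\cL)^\vee\simeq\Lambda^k\cL,
\]
and Theorem~\ref{thm:support} gives $\cW_{2g-k}\simeq\cW_k[-2(g-k)]$.
\end{proof}

\begin{corr}
For a prime $p$, the following conditions are equivalent:
\begin{enumerate}[(a)]
\item $H^*(\oJ_C,\ZZ)$ has no $p$-torsion;
\item $H^*(C^{[n]},\ZZ)$ has no $p$-torsion for any $n$;
\item $H^*(C^{[g]},\ZZ)$ has no $p$-torsion;
\item for every $k$, the stalks of $\IC(\Lambda^k\cL)$ at $x$ have the same dimension over $\FF_p$ and over $\QQ$.
\end{enumerate}
\end{corr}
\begin{proof}
Each condition says that none of the integral groups $W^*_k(C)$ has $p$-torsion. For (c) we use the symmetry $k\leftrightarrow2g-k$, and for (d) the universal coefficient theorem.
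\end{proof}

The same formula holds for integral Chow groups, graded by codimension.

\begin{corr}
There are abelian groups $A^c_k$, which vanish for $k>2g$, such that
\[
\CH_{n-c}(C^{[n]})\simeq\bigoplus_{k+j\leq n}A_k^{c-j},\qquad
\CH_{g-c}(\oJ_C)\simeq\bigoplus_{k=0}^{2g}A^c_k.
\]
\end{corr}
\begin{proof}
The point $x$ is a smooth variety, projective over $B$. Apply the functor $M\mapsto\Hom(h(x),M(b+c))$ to Theorem~\ref{thm:motive}, and let $A^c_k$ be its value on $W_k$.
\end{proof}

\subsection{Punctual Hilbert schemes}
Suppose now that $C$ is rational, with a single singular point $o$, which is unibranch. Every unibranch planar singularity occurs on such a curve, and $\oJ_C$ is homeomorphic to its Jacobi factor, see \cite{Bea}. Let $C^{[n]}_o\subset C^{[n]}$ be the locus of subschemes supported at $o$.

\begin{prop}
We have $H^*(C^{[n]}_o,\kk)\simeq\bigoplus_{k\leq n}W^*_k(C)$. The Abel--Jacobi map induces a split surjection $H^*(\oJ_C,\kk)\to H^*(C^{[n]}_o,\kk)$.
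\end{prop}
\begin{proof}
By \eqref{eq:decomp} and Lemmas~\ref{lm:AJ} and~\ref{lm:stalk}, both claims hold with $U^{[n]}$ in place of $C^{[n]}_o$. It remains to show that restriction from the former to the latter is an isomorphism on cohomology.

The normalization is a homeomorphism $\CC\to U$, and we may assume that it takes $0$ to $o$. It identifies $\Sym^nU$ with $\Sym^n\CC\simeq\CC^n$. Scaling by $\mathbb R_{>0}$ contracts this space to the point $n\cdot o$, and preserves the strata $S_m$ from the proof of Proposition~\ref{prop:vanish}. Over $S_m$, the Hilbert--Chow map $\rho$ is a trivial bundle with fiber $C^{[m]}_o$. Hence $R\rho_*\kk$ is conic, and its cohomology equals its stalk at $n\cdot o$ by \cite[Proposition 3.7.5]{KS}. This stalk is $H^*(C^{[n]}_o,\kk)$.
\end{proof}

\begin{corr}
If the Jacobi factor of a unibranch planar singularity is paved by affine spaces, then the integral cohomology of all its punctual Hilbert schemes is torsion-free and concentrated in even degrees.\qed
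\end{corr}

\end{document}
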